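\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bC}{\mathbf{C}}\newcommand{\bD}{\mathbf{D}}\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}\newcommand{\bG}{\mathbf{G}}\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fg}{\mathfrak{g}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fS}{\mathfrak{S}}
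\newcommand{\rH}{\mathrm{H}}\newcommand{\rN}{\mathrm{N}}
\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\reg}{\mathrm{reg}}
\let\ol\overline
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\sn}{sn}\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title{Independence of $\ell$ for invariants of compatible systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\{\rho_\lambda\}$ be a semi-simple compatible system of Galois representations of a number field whose Frobenius polynomials have moderate height, such as the semi-simplified cohomology of a smooth projective variety. We prove that, in every tensor construction on $\rho_\lambda$, the vectors with finite Galois orbit form a space whose dimension is constant on a density~1 set of primes. Thus Lie-irreducibility at a positive density of primes implies irreducibility and residual irreducibility at density~1, and the strong Tate conjecture for a given variety holds at a set of primes of density~0 or~1. The proof recovers Haar measure on the monodromy group from the Galois groups of Frobenius polynomials. It uses the recently established zero-free half-plane for Dedekind zeta functions.
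\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The members of a compatible system are expected to decompose in the same way. We prove a density~1 form of this expectation over an arbitrary number field:

\begin{theorem}[Informal version]
The number of independent Tate classes in a compatible system is the same at a density~1 set of primes.
\end{theorem}

No regularity, self-duality or automorphy is assumed, and the monodromy groups are unrestricted. We first give the exact statement and compare it with what was known, and then explain the method.

\subsection{The main theorem}

Let $F$ and $E$ be number fields, and write $\Gamma_k$ for the absolute Galois group of a field $k$. We use compatible systems in the sense of Patrikis, Snowden and Wiles \cite{psw}. Thus we are given continuous representations $\rho_\lambda\colon\Gamma_F\to\GL_n(E_\lambda)$, for the places $\lambda$ of $E$ above all but finitely many rational primes $\ell$, and a finite set $S$ of places of $F$, such that for $v\notin S$:
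\begin{itemize}
\item if $v\nmid\ell$, then $\rho_\lambda$ is unramified at $v$, and $\rho_\lambda(\Frob_v)$ has characteristic polynomial $P_v\in E[x]$ independent of $\lambda$;
\item if $v\mid\ell$, then $\rho_\lambda$ is crystalline at $v$, with Hodge--Tate weights in a fixed finite set.
\end{itemize}
We always take the $\rho_\lambda$ to be semi-simple. Call the system \emph{moderate} if the logarithmic height of $P_v$ is $O_\varepsilon(\rN v^{\varepsilon})$ for every $\varepsilon>0$. For a system coming from geometry this height is $O(\log\rN v)$.

Let $G_\lambda$ be the Zariski closure of the image of $\rho_\lambda$, and $G_\lambda^\circ$ its identity component. Let $\ol\rho_\lambda$ be the semi-simplified reduction. Density means Dirichlet density, and $\Sigma(\Pi)$ is the set of places of $E$ above a set $\Pi$ of primes.

\begin{theorem}\label{thm:main}
Let $\{\rho_\lambda\}$ be a moderate compatible system. There are a set $\Pi$ of primes of density~1 and an integer $N\ge1$ such that, for every algebraic representation $\xi$ of $\GL_n$ over $\bQ$:
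\begin{enumerate}
\item[(a)] $\dim\xi^{G_\lambda^\circ}$ is the same for all $\lambda\in\Sigma(\Pi)$;
\item[(b)] $\dim\xi^{G_\lambda}$ is the same for all $\lambda\in\Sigma(\Pi)$ of residue characteristic $\ell\equiv1\pmod N$.
\end{enumerate}
\end{theorem}

If $E$ is enlarged to contain $\mu_N$, then (b) covers a density~1 set of places of $E$.

The main theorem of \cite{psw} deduces residual irreducibility at density~1 from irreducibility in characteristic zero at density~1. The latter can be hard to check, and some methods yield only a positive density of primes (see \cite{pt}). This is now enough. Recall that $\rho_\lambda$ is absolutely Lie-irreducible if its restriction to each open subgroup is absolutely irreducible.

\begin{corollary}\label{cor:irr}
Let $\{\rho_\lambda\}$ be moderate. Suppose that for each $\ell$ in a set of positive upper density there is some $\lambda\mid\ell$ with $\rho_\lambda$ absolutely Lie-irreducible. Then for all $\lambda$ above a density~1 set of primes, $\rho_\lambda$ is absolutely Lie-irreducible and $\ol\rho_\lambda$ is absolutely irreducible. Within the primes $\ell\equiv1\pmod N$, the same holds with ``irreducible'' in place of ``Lie-irreducible.''
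\end{corollary}

Next let $X/F$ be a smooth projective variety and fix $i$. Let $t_\ell$ be the total dimension of the Jordan--H\"older factors of $\rH^{2i}(X_{\ol F},\bQ_\ell(i))$ on which $\Gamma_F$ acts through a finite quotient. The strong Tate conjecture at $\ell$ says that the classes of algebraic cycles on $X_{\ol F}$ span a subspace of dimension $t_\ell$.

\begin{corollary}\label{cor:tate}
The number $t_\ell$ is constant on a density~1 set of primes. The set of $\ell$ at which the strong Tate conjecture holds for $(X,i)$ has density~$0$ or~$1$.
\end{corollary}

\subsection{Previous work}

For pure systems over a global function field, the dimension of the invariants is the order of a pole of an $L$-function \cite{deligne}, and so does not depend on $\ell$. Over a number field the needed analytic continuation is unknown. Serre showed that the component group and the formal character of the monodromy group are independent of $\ell$. Hui \cite{hui} did the same for the formal character of the derived group, and B\"ockle and Hui \cite{bh} for the maximal potentially abelian quotient. These invariants do not distinguish $\mathbf{Sp}_4$ from its reducible subgroup $\mathbf{SL}_2\times\mathbf{SL}_2$.

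The closest result is due to Larsen and Pink \cite[\S9]{lp2}. On a density~1 set, the isomorphism class of the Weyl group depends only on the Frobenius class of $\ell$ in some number field. They obtain the same for the group and its representation when Lie-irreducibility is assumed throughout. Their arguments apply to abstract groups with Frobenius elements, and in that generality the monodromy can vary with $\ell$ \cite[\S10]{lp2}. The numbers in Theorem~\ref{thm:main} are the dimension data of \cite{lp1}. For abelian varieties much more is available: Faltings' theorem treats endomorphisms, and a proof of the Mumford--Tate conjecture has been announced \cite{oamt}. We use neither.

\subsection{The main idea}

Suppose for this sketch that $E=\bQ$ and that the monodromy group $G_\ell$ is connected. Its maximal torus $T$ does not depend on $\ell$. Weyl's integration formula expresses $\dim\xi^{G_\ell}$ as an integral over $T$ against $|\Delta_\ell|^2$, where $\Delta_\ell$ is the Weyl denominator. So we must compare the $\Delta_\ell$.

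As in \cite{lp2}, different primes are linked by the splitting fields of the $P_v$; we also adjoin square roots of the roots. For fixed $\ell$ and varying $v$, the Frobenius at $\ell$ in these fields is equidistributed in cosets of a finite quotient of the affine Weyl group of $G_\ell$. We see this only up to conjugacy in a larger finite group $\cB$, which is independent of $\ell$. What can be measured is therefore the trace of Frobenius on the Weyl invariants in a representation of $\cB$.

The key observation is that these traces determine the integrals we want. The function $\Delta_\ell$ is the first Dirichlet eigenfunction of the Laplacian on an alcove, and its eigenvalue is simple. In the representation of $\cB$ that it generates, the trace is thus $\pm1$ and cannot cancel. This step is modelled on Sunada's method in spectral geometry \cite{sunada}. We take the least eigenvalue that occurs with positive density and get a function of $\ell$ with values in $\{0,\pm1\}$. By exchanging the averages over $v$ and $\ell$, we show that it is the character of an Artin representation. That representation must have dimension one, so the function vanishes only on a set of density zero.

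The exchange needs Chebotarev's theorem with a power saving, which comes from the following result. It extends the work \cite{oaqrh} on Dirichlet $L$-functions.

\begin{theorem}[Cureton--Thorner {\cite[Theorem~1.1]{ct}}; see also Liu {\cite[Theorem~17.1]{liu}}]\label{thm:qrh}
There is an absolute constant $\vartheta<1$ such that no Dedekind zeta function has a zero with real part greater than $\vartheta$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:qrh} is taken from 2026 preprints, and all our results depend on it. The value of $\vartheta$ is immaterial. One expects Theorem~\ref{thm:main} to hold at every prime and with $N=1$. We prove neither of these, nor residual irreducibility at all but finitely many primes.
\end{remark}

\section{Eigenvalues of Frobenius}\label{s:eig}

\subsection{Reduction to one component}

Fix $\ol\bQ\subset\bC$ and put $J=\Hom(E,\ol\bQ)$. The representations $\rho_\ell=\bigoplus_{\lambda\mid\ell}\rho_\lambda$, on $\bQ_\ell$-vector spaces $V_\ell$, form a compatible system with rational coefficients. Let $\Gamma_\ell$ be the image of $\rho_\ell$ and $G_\ell$ its Zariski closure. By Serre's theorem \cite[Proposition~6.14]{lp2}, the kernel of $\Gamma_F\to\pi_0(G_\ell)$ cuts out an extension $F'/F$ independent of $\ell$.

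An embedding $j\colon\ol\bQ\to\ol\bQ_\ell$ gives a decomposition $V_\ell\otimes\ol\bQ_\ell=\bigoplus_{\iota\in J}V_\iota$, where $E$ acts on $V_\iota$ through $j\iota$. We will deduce Theorem~\ref{thm:main} from the following statement.

\begin{theorem}\label{thm:coset}
Suppose that the system is moderate and that $\Gal(F'/F)$ is generated by an element $c$. There are an integer $m$, equal to $1$ if $c=1$, a density~1 set $\cL_1$ of primes of $K=\bQ(\mu_{2m})$, and numbers $t(\xi,\iota)\in K$, such that
\[
\tr\big(c\mid\xi(V_\iota)^{G_\ell^\circ}\big)=j(t(\xi,\iota))
\]
for all $\xi$, all $\iota\in J$, and all $j$ that induce a prime in $\cL_1$.
\end{theorem}

We keep the hypotheses of this theorem until it is proved. Let $C\subset G_\ell$ be the component corresponding to $c$.

\subsection{Cartan cosets}\label{ss:cartan}

A \emph{Cartan coset} in $C_{\ol\bQ_\ell}$ is a subvariety $\gamma T$, where $\gamma\in C$ has finite order and $T$ is a maximal torus of its centralizer in $G_\ell^\circ$. We use the following standard facts (see \cite[IV.4]{btd}, \cite{mohrdieck}). Cartan cosets exist, and any two are conjugate under $G_\ell^\circ$. Every semi-simple element of $C$ lies in one. The torus $T$ is maximal in the centralizer of each element of $\gamma T$. When $c=1$, Cartan cosets are just maximal tori.

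Let $\bD=\prod_{\iota\in J}\bG_m^n$, with its action of $\fS_0=\prod_{\iota\in J}S_n$. Diagonalizing a Cartan coset on each $V_\iota$ identifies it with a torsion translate $Y_j$ of a subtorus of $\bD$. The characteristic polynomials on the $V_\iota$ map $C$ onto the image of $Y_j$ in $\bD/\fS_0$. By Chebotarev's theorem, this image is the Zariski closure of the points $(\iota P_v)_\iota$, where $v$ runs over the places with Artin symbol $c$ outside any large enough finite set. So $\fS_0Y_j$ is independent of $\ell$ and $j$. After reordering bases we may assume that all the $Y_j$ are equal to a single
\[
Y=\zeta T\subset\bD,
\]
with $T$ a subtorus and $\zeta$ a point of finite order $m$. If $c=1$ we take $\zeta=1$. Put $K=\bQ(\mu_{2m})$.

Let $\cL$ be the set of degree one primes $\fl$ of $K$ whose residue characteristic $\ell$ is sufficiently large; we discard finitely many primes whenever convenient. For each $\fl\in\cL$, fix an embedding $j$ inducing it, and an identification of a Cartan coset with $Y$ as above. We use $j$ to view $K$ inside $\bQ_\ell$. Also fix a Frobenius element $\Frob_\fl\in\Gamma_{\bQ_\ell}\subset\Gamma_K$.

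\subsection{A torsor}\label{ss:torsor}

Let $\fS$ be the group of permutations of the coordinates of $\bD$ that permute the blocks $\iota\in J$ as some element of $\Gamma_K$ does. Taking eigenvalues gives a morphism $\ch\colon C\to\bD/\fS$, defined over $\bQ_\ell$. For $v\notin S$ with Artin symbol $c$, the roots of the $\iota P_v$ give a point $x_v\in(\bD/\fS)(K)$, and $\ch(\rho_\ell(\Frob_v))=x_v$ if $v\nmid\ell$.

Let $\cA$ be the group of automorphisms of $Y$ induced by its stabilizer in $\fS$. Define
\[
p\colon T\to Y,\qquad p(u)=\zeta u^2,
\]
and let $\cB$ be the group of automorphisms of the variety $T$ that cover an element of $\cA$. It is an extension of $\cA$ by $T[2]$. Each $b\in\cB$ has the form $u\mapsto z\,w(u)$, where $z\in T[2m]$ and $w$ is an automorphism of the group $T$. In particular $b$ is defined over $K$. The map $w$ preserves the inner product on $X_*(T)$ induced by the standard one on $X_*(\bD)$. Put $\det(b)=\det(w)=\pm1$.

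We now work over $R=\bZ[\mu_{2m},1/(2m\,\#\fS)]$. Choose a finite $\fS$-stable set of characters $\eta$ of $\bD$ that contains all ratios of coordinates and a basis of the characters trivial on $T$. Let $\cE$ be the set of functions $\eta-z$, with $\eta$ in this set and $z\in\mu_m$. Let $Y^{\reg}\subset Y$ be the locus where every member of $\cE$ not identically zero on $Y$ is invertible. It is $\cA$-stable and meets every fiber over $R$.

Let $y$ be a point of $Y^{\reg}$ and $a\in\fS$. If $ay\in Y$ then $aY=Y$, and if $ay=y$ then $a$ fixes $Y$ pointwise. Indeed, both hypotheses are given by the vanishing of members of $\cE$. Hence $U=Y^{\reg}/\cA$ is open in the closed subscheme $(\fS Y)/\fS$ of $\bD/\fS$, and
\begin{equation}\label{eq:torsor}
p^{-1}(Y^{\reg})\longrightarrow U
\end{equation}
is a $\cB$-torsor. For a field $k$ over $R$, a point $x\in U(k)$, and a geometric point $u$ above $x$, define $r_x\colon\Gamma_k\to\cB$ by $\sigma(u)=r_x(\sigma)^{-1}u$. This is a homomorphism, and its conjugacy class does not depend on $u$.

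\begin{lemma}\label{lem:height}
If $x_v\in U(K)$, then $x_v\in U(\cO_K[1/B_v])$ for an integer $B_v\ge2$ with $\log B_v\ll_\varepsilon\rN v^\varepsilon$. In particular $r_{x_v}$ is unramified outside $B_v$.
\end{lemma}

\begin{proof}
Lift $x_v$ to $y\in Y^{\reg}(\ol\bQ)$. We must invert the primes where some coordinate of $y$, or some nonzero value at $y$ of a member of $\cE$, is not a unit. These are boundedly many algebraic numbers of bounded degree. Their heights are $O_\varepsilon(\rN v^\varepsilon)$, since the system is moderate.
\end{proof}

Call $g\in C$ \emph{regular} if $\ch(g)\in U$. The eigenvalues of $Y$ on $\fg=\Lie(G_\ell)$ are ratios of coordinates, so the centralizer of a point of $Y^{\reg}$ has identity component $T$. By the Jordan decomposition, a regular element is therefore semi-simple, and so is $G_\ell^\circ$-conjugate to a point of $Y^{\reg}$.

\section{The Weyl denominator}\label{s:weyl}

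Fix $\fl\in\cL$. The coset $Y$ acts diagonally on $\fg/\Lie(T)$. Its eigenvalues are functions $\beta(\zeta t)=\beta(\zeta)\dot\beta(t)$, with $\beta(\zeta)\in\mu_m$ and $\dot\beta\in X^*(T)$, and none is identically $1$. The trace form of $V_\ell$ is nondegenerate on $\fg$, so the non-constant eigenvalues come in pairs $\beta^{\pm1}$. Choose one from each pair, with multiplicity, and define the Laurent polynomial
\[
\Delta_\fl=\prod_\beta\big(\dot\beta^{-1}-\beta(\zeta)\dot\beta\big)\in K[X^*(T)].
\]
There are only finitely many possibilities for $\Delta_\fl$, since each $\beta$ is a ratio of coordinates. Writing $D(y)=\det(1-\Ad(y)\mid\fg/\Lie(T))$, we have
\begin{equation}\label{eq:square}
D\circ p=\kappa_1\Delta_\fl^2\qquad\text{for some }\kappa_1\in K^\times.
\end{equation}

Let $\phi_{\xi,\iota}$ be the character of $\xi(V_\iota)$, restricted to $Y$ and pulled back by $p$. This Laurent polynomial does not depend on $\fl$. Apply Weyl's integration formula for a component of a compact group \cite{wendt} to a compact form of $G_\ell$. It gives the equality in $K$
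\begin{equation}\label{eq:weyl}
\tr\big(c\mid\xi(V_\iota)^{G_\ell^\circ}\big)=\frac{\int\phi_{\xi,\iota}\,|\Delta_\fl|^2}{\int|\Delta_\fl|^2},
\end{equation}
the integrals being over the maximal compact subgroup of $T(\bC)$.

\subsection{The first eigenspace}

Let $\cB$ act on $\cV=\bC[X^*(T)]$ by
\[
b\cdot f=\det(b)\;f\circ b^{-1}.
\]
This action is unitary for the $L^2$ inner product. It preserves the finite-dimensional subspaces $\cV_e$ spanned by the characters $\eta$ with $|\eta|^2=e$.

A \emph{wall} is an irreducible component of the zero locus of $\Delta_\fl$. Let $Z$ be a wall, arising from the factor $\beta$, and let $u_1\in Z$. Then $Z=u_1(\ker\dot\beta)^\circ$, and $\dot\beta$ is a root of the connected centralizer of $p(u_1)$, a reductive group with maximal torus $T$. Its root system is reduced and its root spaces are lines, so no other factor vanishes on $Z$. Thus $\Delta_\fl$ has a simple zero along each wall.

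Let $w$ be the reflection in $\dot\beta$, and define $b_Z(u_1t)=u_1w(t)$. This is the orthogonal reflection fixing $Z$ pointwise. It covers the action on $Y$ of an element of $G_\ell^\circ$ that normalizes $Y$. Such an element permutes the eigenvalues of $Y$ on each $V_\iota$, so $b_Z\in\cB$. Moreover $b_Z$ preserves the functions $D\circ p$ and $\phi_{\xi,\iota}$. Let $W_\fl\subset\cB$ be the group generated by the $b_Z$.

\begin{proposition}\label{prop:ground}
The element $\Delta_\fl$ lies in a single space $\cV_{e_\fl}$. We have $\cV_{e_\fl}^{W_\fl}=\bC\Delta_\fl$, and $\cV_e^{W_\fl}=0$ for $e<e_\fl$.
\end{proposition}

\begin{proof}
By \eqref{eq:square}, $\Delta_\fl\circ b_Z=\pm\Delta_\fl$. The sign is $-1$ because the zero along $Z$ is simple. So $\Delta_\fl\in\cV^{W_\fl}$. Conversely, any $f\in\cV^{W_\fl}$ vanishes on every wall, and hence equals $\Delta_\fl g$ for a Laurent polynomial $g$.

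The Newton polytope of $\Delta_\fl$ is symmetric about the origin. Let $\pm\eta_0$ be points of greatest length in it, and put $e_\fl=|\eta_0|^2$. If $\eta$ occurs in $g$, then the Newton polytope of $f$ contains $\eta\pm\eta_0$. One of these has squared length at least $e_\fl+|\eta|^2$. Therefore the only invariants in $\bigoplus_{e\le e_\fl}\cV_e$ are the scalar multiples of $\Delta_\fl$. Each graded piece of $\Delta_\fl$ is invariant, and the piece in $\cV_{e_\fl}$ is nonzero, so it is all of $\Delta_\fl$.
\end{proof}

Fix $\xi$, and let $\mathbf t(\fl)\in K^J$ be the tuple of the numbers \eqref{eq:weyl}. Let $\Gamma_K$ act on $K^J$ by permuting $J$.

\begin{corollary}\label{cor:orbit}
If $\Delta_{\fl'}$ lies in the representation of $\cB$ generated by $\Delta_\fl$, then $\mathbf t(\fl')$ and $\mathbf t(\fl)$ are in the same $\Gamma_K$-orbit.
\end{corollary}

\begin{proof}
Both elements lie in the same $\cV_e$. Let $M_\iota$ be the operator on $\cV_e$ that multiplies by $\phi_{\xi,\iota}$ and projects back orthogonally. It commutes with $W_\fl$. By Proposition~\ref{prop:ground}, $\Delta_\fl$ is a joint eigenvector of the $M_\iota$, and by \eqref{eq:weyl} its tuple of eigenvalues is $\mathbf t(\fl)$. The same holds for $\fl'$. Conjugation by $b\in\cB$ permutes the $M_\iota$ as an element of $\Gamma_K$ does. So each $b\cdot\Delta_\fl$ is a joint eigenvector with tuple in the orbit of $\mathbf t(\fl)$. A joint eigenvector in their span has one of these tuples.
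\end{proof}

\subsection{The spinor norm}

For a field $k\supset\bQ_\ell$, let $\sn\colon G_\ell(k)\to k^\times/k^{\times2}$ be the spinor norm of the adjoint action on $\fg_k$, taken with its trace form. We normalize it so that the reflection in $x$ has spinor norm $(x,x)/2$. It is a homomorphism. It is trivial on the image of the $k$-points of the simply connected cover of the derived group of $G_\ell^\circ$, because the adjoint action of that cover lifts to the spin group. For semi-simple $g$, Zassenhaus' formula \cite{zassenhaus} reads
\begin{equation}\label{eq:zass}
\sn(g)=\det(1-\Ad(g)\mid\fg/\fg^g)\cdot\disc(\fg^g)\cdot\disc(\fg).
\end{equation}
For $a\in k^\times$, write $\chi_a(\sigma)=\sigma(\sqrt a)/\sqrt a$.

\begin{lemma}\label{lem:sign}
There is $\kappa\in\bQ_\ell^\times$ with the following property. Let $k\supset\bQ_\ell$ be a field and $g\in C(k)$ a regular element. Define $r=r_{\ch(g)}$ using a point $u$ such that $p(u)$ is conjugate to $g$ under $G_\ell^\circ(\ol k)$. Then
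\[
r(\sigma)\cdot\Delta_\fl=\chi_{\kappa\sn(g)}(\sigma)\,\Delta_\fl\qquad(\sigma\in\Gamma_k).
\]
\end{lemma}

\begin{proof}
Write $g=hp(u)h^{-1}$. The coset $hYh^{-1}$ is the translate by $g$ of the connected centralizer of $g$, so it is defined over $k$. Each $\sigma$ permutes its eigenvalues on the $V_\iota$ through an element of $\fS$. Transported to $Y$, the action of $\sigma$ is therefore $y\mapsto a(\sigma y)$ for some $a\in\cA$. This action fixes $p(u)$, so $a$ is the image of $r(\sigma)$.

The function $D$ is defined over $k$ for both $k$-structures on $Y$. Hence $D\circ a=D$, and $\Delta_\fl\circ r(\sigma)^{-1}=\pm\Delta_\fl$ by \eqref{eq:square}. Evaluating at $u$ shows that the sign is $\sigma(\Delta_\fl(u))/\Delta_\fl(u)=\chi_{\kappa_1D(p(u))}(\sigma)$.

The quadratic space $\fg^g$ is the twist of $X_*(T)\otimes k$ by the linear part of $r$. So $\det r=\chi_{\kappa_2\disc(\fg^g)}$, where $\kappa_2$ is the discriminant of $X_*(T)$. Multiply the two signs and apply \eqref{eq:zass}, with $\kappa=\kappa_1\kappa_2\disc(\fg)$.
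\end{proof}

Put $\epsilon_\fl(g)=\chi_{\sn(g)}(\Frob_\fl)$. This is a continuous character $\Gamma_\ell\to\{\pm1\}$.

\section{Averages over the residual image}\label{s:avg}

We need the following theorem, which rests on work of Larsen \cite{larsen}.

\begin{theorem}[{\cite[Theorem~1.7]{psw}}]\label{thm:psw}
For $\ell$ in a set of density~1 there is a reductive group scheme $\cG/\bZ_\ell$, possibly disconnected, with generic fiber $G_\ell$, such that $\Gamma_\ell$ is a subgroup of $\cG(\bZ_\ell)$ of index bounded independently of $\ell$.
\end{theorem}

Let $\cL_0\subset\cL$ be the set of primes above such $\ell$; it has density~1. For $\fl\in\cL_0$, let $\pi\colon\cH\to\cG^\circ$ be the simply connected cover of the derived group. Let $\ol\Gamma_\ell$ and $Q_\ell$ be the images of $\Gamma_\ell$ and $\cH(\bF_\ell)$ in $\cG(\bF_\ell)$.

Since $\ell$ is large, $Q_\ell$ is a perfect normal subgroup generated by elements of $\ell$-power order, and $\cG(\bF_\ell)/Q_\ell$ is solvable of order prime to $\ell$. A subgroup of index less than $\ell$ contains every element of $\ell$-power order, so $Q_\ell\subset\ol\Gamma_\ell$. The character $\epsilon_\fl$ factors through $\ol\Gamma_\ell/Q_\ell$.

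\begin{lemma}\label{lem:indep}
Let $F^{\rm sol}$ be the maximal solvable extension of $F$. If $\fl,\fl'\in\cL_0$ and $\ell\ne\ell'$, then the image of $\Gamma_{F^{\rm sol}}$ in $\ol\Gamma_\ell\times\ol\Gamma_{\ell'}$ is $Q_\ell\times Q_{\ell'}$.
\end{lemma}

\begin{proof}
Its image in $\ol\Gamma_\ell$ is the last term of the derived series, which is $Q_\ell$. The simple quotients of $Q_\ell$ are of Lie type in characteristic $\ell$. No simple group is of Lie type in two different characteristics $\ge5$ (see \cite{serreind}, where this is used in the same way). Apply Goursat's lemma.
\end{proof}

Let $\tau\subset\cV_e$ be a subrepresentation of $\cB$. For any $\fl\in\cL$ and $g\in\Gamma_\ell\cap C$, let $\ol x\in(\bD/\fS)(\bF_\ell)$ be the reduction of $\ch(g)$. Define
\[
f_\fl(g)=\begin{cases}\tr\big(r_{\ol x}(\Frob_\fl)\mid\tau\big)&\text{if }\ol x\in U(\bF_\ell),\\0&\text{otherwise.}\end{cases}
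\]
The next result is an equidistribution statement of the kind familiar from \cite{lp2} and \cite{jkz}, with the affine Weyl group in place of the Weyl group.

\begin{proposition}\label{prop:avg}
Let $\fl\in\cL_0$ satisfy $e_\fl\ge e$. There is $s'_\fl\in\{0,\pm1\}$, nonzero exactly when $\Delta_\fl\in\tau$, such that the mean of $f_\fl$ over $Q_\ell g$ is
\[
s'_\fl\,\epsilon_\fl(g)+O(\ell^{-1/2})
\]
for all $g\in\Gamma_\ell\cap C$ outside a set of measure $O(1/\ell)$. The constants do not depend on $\fl$.
\end{proposition}

\begin{proof}
Let $\cC$ be the component of $\cG$ with generic fiber $C$, and let $\cO$ be the strict henselization of $\bZ_\ell$. The map $\ch$ is integral on $\cC(\cO)$ and $\cC$ is smooth, so $\ch$ extends to $\cC$. In particular $f_\fl(g)$ depends only on the image of $g$ in $\cG(\bF_\ell)$.

The root datum of $G_\ell^\circ$, with the weights of the $V_\iota$, belongs to a finite list (apply \S\ref{ss:cartan} over $F'$). For $\gamma\in\cC(\cO)$, the coordinates of $h\mapsto\ch(h\gamma)$ are matrix coefficients of representations of $G_\ell^\circ$ with bounded weights. So over $\ol\bF_\ell$ the varieties below are defined by boundedly many equations of bounded degree. The Lang--Weil estimates for them and their twists are therefore uniform in $\ell$ and $\gamma$, by \cite{deligne} and \cite{katz}.

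\emph{Step 1: integral Cartan cosets.} Given $g$, let $\gamma$ be its prime-to-$\ell$ part in $\Gamma_\ell$. It has finite order, lies in $C$, and gives the same coset of $Q_\ell$ and the same point $\ol x$ as $g$. We will use that the fixed scheme of an automorphism of order prime to $\ell$ of a reductive $\cO$-group is smooth, with reductive identity component \cite[A.8.10, A.8.12]{cgp}.

Let $\cT$ be a maximal torus of the centralizer of $\gamma$ in $\cG^\circ_\cO$. The generic fiber of $\gamma\cT$ is a Cartan coset. Conjugating it by $G_\ell^\circ(\ol\bQ_\ell)$ to the one fixed in \S\ref{ss:cartan} identifies $\gamma\cT$ with $Y_\cO$, compatibly with $\ch$. Hence $\ch^{-1}(U)$ meets the special fiber of $\cC$, and its complement contains a proportion $O(1/\ell)$ of $\cC(\bF_\ell)$. Since $\Gamma_\ell$ has bounded index, we may discard a set of measure $O(1/\ell)$ and assume that $\ol x\in U$. Then $\gamma$ is regular.

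Let $\cH^{\reg}\subset\cH$ be the open subscheme where $\ch(\pi(h)\gamma)\in U$, and let $\cX\to\cH^{\reg}$ be the pullback of the torsor \eqref{eq:torsor}. Choose $u_0\in T(\cO)$ with $p(u_0)=\gamma$. Let $\Lambda\subset\cB$ be the stabilizer of the component of $\cX_{\ol\bF_\ell}$ through $(1,u_0)$. By Chebotarev's theorem over $\bF_\ell$, the mean that we want is
\begin{equation}\label{eq:mean}
\tr\big(r_{\ch(\gamma)}(\Frob_\fl)\mid\tau^\Lambda\big)+O(\ell^{-1/2}),
\end{equation}
where $r_{\ch(\gamma)}$ is defined using $u_0$.

\emph{Step 2: $\Lambda$ contains $W_\fl$.} Let $\theta$ be the automorphism of $\cH$ induced by $\gamma$. The identity component $\cT'$ of its fixed scheme over $\cO$ is a torus. Since $\pi(hs^2\theta(h)^{-1})\gamma$ is the conjugate by $\pi(h)$ of $p(u_0\pi(s))$, the formula
\[
\Phi(h,s)=\big(hs^2\theta(h)^{-1},\;u_0\pi(s)\big)
\]
defines a map to $\cX$ from the open subscheme of $\cH\times\cT'$ where $p(u_0\pi(s))\in Y^{\reg}$. The fibers of this subscheme over $\cO$ are geometrically irreducible, and $\Phi(1,1)=(1,u_0)$.

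Let $Z$ be a wall, arising from $\beta$. As $\ell$ is large, $Z$ is a translate of $(\ker\dot\beta)^\circ$ by a point of finite order prime to $\ell$. The torus $T$ is generated by $\pi(\cT')$ and a central torus of $G_\ell^\circ$, so $\cT'$ surjects onto $T/(\ker\dot\beta)^\circ$. Hence there is $s_1\in\cT'(\cO)$, of finite order prime to $\ell$, with $u_1=u_0\pi(s_1)\in Z$.

The connected centralizer of $p(u_1)=\pi(s_1)^2\gamma$ in $\cH_\cO$ is reductive, with maximal torus $\cT'$ and root $\dot\beta$. Let $n\in\cH(\cO)$ represent the corresponding reflection $w$ in this centralizer. Then $\theta(n)=s_1^{-2}ns_1^2$, and for general $s\in\cT'$ we get
\[
\Phi(n,s_1s)=\big(w(s)^2s_1^2,\;u_1\pi(s)\big),\qquad
\Phi(1,s_1w(s))=\big(w(s)^2s_1^2,\;u_1\pi(w(s))\big).
\]
In the special fiber both points lie on the component through $(1,u_0)$, and they differ by $b_Z$. So $b_Z\in\Lambda$.

\emph{Step 3: $\Lambda$ fixes $\Delta_\fl$.} Let $\Lambda'$ be the stabilizer of the component of $\cX_{\ol\bQ_\ell}$ through $(1,u_0)$. Since $\cX$ is smooth, distinct geometric components of its generic fiber have disjoint closures. Thus $\Lambda\subset\Lambda'$.

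The first coordinate of $\Phi$ has surjective differential at $(1,1)$, because $\theta$ is semi-simple. So $\Phi$ dominates this component. At its generic point $(h,u)$, the element $\pi(h)\gamma$ is therefore $G_\ell^\circ$-conjugate to $p(u)$. Apply Lemma~\ref{lem:sign} over the function field $k$ of $\cH_{\ol\bQ_\ell}$. The image of $r$ is $\Lambda'$, and $\kappa\sn(\pi(h)\gamma)=\kappa\sn(\gamma)$ is a square in $k$. Hence $\Lambda'$ fixes $\Delta_\fl$.

By Steps 2 and 3 and Proposition~\ref{prop:ground}, $\tau^\Lambda=\tau\cap\bC\Delta_\fl$. If this space is nonzero, Lemma~\ref{lem:sign} with $k=\bQ_\ell$ shows that the trace in \eqref{eq:mean} is $\chi_\kappa(\Frob_\fl)\epsilon_\fl(\gamma)$. Finally $\epsilon_\fl(\gamma)=\epsilon_\fl(g)$.
\end{proof}

\section{Independence of \texorpdfstring{$\ell$}{l}}\label{s:ind}

\subsection{A general result on Artin characters}

Theorem~\ref{thm:qrh} has the following standard consequence. There is an absolute constant $0<\delta<1/2$ such that, for a Galois extension $M/k$ of number fields, a class function $\phi$ on its Galois group with $|\phi|\le1$, and $x\ge2$,
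\begin{equation}\label{eq:cheb}
\sum_{\rN\mathfrak p\le x}\phi(\Frob_{\mathfrak p})=\langle\phi,1\rangle\Li(x)+O\big(x^{1-\delta}(\log3d_M)^2\big).
\end{equation}
Here $d_M$ is the absolute value of the discriminant. To obtain this, insert the zero-free half-plane into the explicit formula \cite[Theorem~7.1]{lo} and count zeros with \cite[Lemma~5.4]{lo}. Then sum over the conjugacy classes, of which there are $O(\log3d_M)$ by Minkowski's bound. We also use that $\log d_M\ll[M:\bQ]^2\log B$ if $M/\bQ$ is unramified outside $B\ge2$ \cite[\S1]{serrecheb}.

Let $\Omega\subset\Gamma_F$ be a non-empty open and closed set, stable under conjugation. Write $\bE$ for the mean over $\Omega$. Let $\cP$ consist of all but finitely many of the places $v$ with $\Frob_v\in\Omega$. By an \emph{Artin character} we mean the character of an actual representation with finite image, possibly zero.

\begin{proposition}\label{prop:artin}
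Suppose we are given an Artin character $\psi_v$ of $\Gamma_K$ for each $v\in\cP$, and a class function $g_\fl$ on $\Omega$ for each $\fl\in\cL$, with the following properties.
\begin{enumerate}
\item[(i)] The $\psi_v$ have bounded degree and factor through groups of bounded order. Each is unramified outside an integer $B_v\ge2$ with $\log B_v\ll_\varepsilon\rN v^\varepsilon$.
\item[(ii)] The $g_\fl$ are uniformly bounded. Each factors through an extension of $F$ of degree $\ell^{O(1)}$, unramified outside $\ell$ and a fixed finite set.
\item[(iii)] $\psi_v(\Frob_\fl)=g_\fl(\Frob_v)$ whenever $\ell\nmid B_v$.
\item[(iv)] For $\fl,\fl'$ in a density~1 subset $\cL'$ of $\cL$ with $\ell<\ell'$, we have
\[
\bE(g_\fl\ol{g_{\fl'}})=\bE(g_\fl)\ol{\bE(g_{\fl'})}+O(\ell^{-1/2}).
\]
\end{enumerate}
Then there is an Artin character $\psi$ of $\Gamma_K$ such that the mean of $|\bE(g_\fl)-\psi(\Frob_\fl)|^2$ over the $\fl\in\cL$ with $\ell\le L$ tends to $0$ as $L\to\infty$.
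\end{proposition}

\begin{proof}
Write $\langle\ ,\ \rangle$ and $\|\ \|$ for the inner product and norm of $L^2(\Gamma_K)$. Write $\langle\ ,\ \rangle_L$ and $\|\ \|_L$ for those of the uniform probability measure on $\{\fl\in\cL:\ell\le L\}$. We view functions on $\Gamma_K$ as functions of $\fl$ by evaluating at $\Frob_\fl$. Put $\nu(\fl)=\bE(g_\fl)$. Let $\bE_X$ be the mean over the $v\in\cP$ with $\rN v\le X$, and put $\Psi_X=\bE_X(\psi_v)$.

By (ii) and \eqref{eq:cheb} there is a constant $A$ such that, for $\ell,\ell'\le L$ and $X\ge L^A$,
\begin{equation}\label{eq:vaspect}
\bE_X\big(g_\fl(\Frob_v)\big)=\nu(\fl)+O(1/L),\qquad
\bE_X\big((g_\fl\ol{g_{\fl'}})(\Frob_v)\big)=\bE(g_\fl\ol{g_{\fl'}})+O(1/L).
\end{equation}
If $\rN v\le L^{2A}$ then $\log B_v\ll L^{\delta/8}$. So by (i) and \eqref{eq:cheb}, for $\rN v,\rN v'\le L^{2A}$,
\begin{equation}\label{eq:laspect}
\langle\psi_v,\psi_{v'}\rangle_L=\langle\psi_v,\psi_{v'}\rangle+O(L^{-\delta/2}).
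\end{equation}
The same holds with any fixed Artin character in place of $\psi_{v'}$. For such $v$, the identity in (iii) fails for only $O(L^{\delta/8})$ primes $\fl$. All our functions are bounded, so with \eqref{eq:vaspect} this gives
\begin{equation}\label{eq:approx}
\|\Psi_X-\nu\|_L^2\ll L^{-1/2}\qquad(L^A\le X\le L^{2A}).
\end{equation}

Take $X=L^A$ and $X\le X'\le X^2$. Then \eqref{eq:laspect} and \eqref{eq:approx} give $\|\Psi_X-\Psi_{X'}\|\ll X^{-\delta/(4A)}$. These bounds are summable along $X,X^2,X^4,\dots$, so $\Psi_X$ converges in $L^2(\Gamma_K)$ to a class function $\psi$. For an irreducible character $\omega$, put
\[
a_\omega=\langle\psi,\omega\rangle=\lim_{X\to\infty}\bE_X\langle\psi_v,\omega\rangle\ge0.
\]

We claim that $a_\omega$ is an integer. Again take $X=L^A$. Uniformly for $\rN v\le X$,
\[
\langle\psi_v,\omega\rangle-\langle\nu,\omega\rangle_L=\big\langle g_\bullet(\Frob_v)-\nu,\;\omega\big\rangle_L+o(1).
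\]
Take the squared absolute value, apply $\bE_X$, and use \eqref{eq:vaspect}. The result is at most $o(1)$ plus a constant times the mean, over pairs with $\ell,\ell'\le L$, of
\[
\big|\bE(g_\fl\ol{g_{\fl'}})-\nu(\fl)\ol{\nu(\fl')}\big|.
\]
A set of Dirichlet density~1 has upper natural density~1. So by (iv) this mean tends to $0$ along some sequence of $L$. Along that sequence, the integers $\langle\psi_v,\omega\rangle$ have variance tending to $0$ and mean tending to $a_\omega$. This proves the claim.

Since $\sum a_\omega^2<\infty$, it follows that $\psi$ is an Artin character. Finally, with $X=L^A$,
\[
\|\nu-\psi\|_L\le\|\nu-\Psi_X\|_L+\|\Psi_X-\psi\|_L=\|\Psi_X-\psi\|+o(1)\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coset}}

Only finitely many Laurent polynomials occur as $\Delta_\fl$. Remove from $\cL_0$ those $\fl$ whose $\Delta_\fl$ occurs only on a subset of density zero. Among the remaining primes choose $\fl_0$ with $e_{\fl_0}$ minimal, and let $\tau$ be the representation of $\cB$ generated by $\Delta_{\fl_0}$. Proposition~\ref{prop:avg} now applies to every $\fl\in\cL_0$. The set
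\[
\cL_1=\{\fl\in\cL_0:\Delta_\fl\in\tau\}
\]
has positive upper density. We will show that it has density~1.

The character $\epsilon_\fl$ could make the mean of $f_\fl$ vanish, so we first remove it by class field theory. Choose a modulus $\fm$ of $F$ such that:
\begin{itemize}
\item the ray class field modulo $\fm$ contains the cyclic extension $F'$;
\item every element $\equiv1\pmod\fm$ is a local square at the places in $S$, the places above $2$, and the infinite places;
\item every unit $\equiv1\pmod\fm$ is a square in $F$.
\end{itemize}
The last condition can be met because there are finitely many classes of non-square units, and each is a non-residue at some prime. Fix an integral ideal $\fa$ prime to $\fm$ with Artin symbol $c$, and let $\Omega\subset\Gamma_F$ be the inverse image of its ray class. Let $\cP$ be the set of primes $v$ in this class. For each of them write $v=\varpi_v\fa$ with $\varpi_v\equiv1\pmod\fm$.

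For large $\ell$, define a function $\Theta_\ell$ on $\Omega$, factoring through the ray class group modulo $\fm\ell$, by
\[
\Theta_\ell(\varpi\fa)=\prod_{w\mid\ell}\Big(1+\Big(\frac{\varpi}{w}\Big)\Big)\qquad(\varpi\equiv1\bmod\fm).
\]
The quadratic residue symbols here are well defined on $\Omega$ by the condition on units. By the Chinese remainder theorem they are independent uniform signs. Hence $\bE(\Theta_\ell)=1$, and $\bE(\Theta_\ell\Theta_{\ell'})=1$ for $\ell\ne\ell'$.

View $f_\fl$ and $\epsilon_\fl$ as functions on $\Omega$ through $\rho_\ell$. If $\Theta_\ell(\varpi\fa)\ne0$, then $\varpi$ is a local square at every place where $\epsilon_\fl$ can ramify. So Artin reciprocity gives
\begin{equation}\label{eq:recip}
\epsilon_\fl\Theta_\ell=\epsilon_\fl(\fa)\Theta_\ell.
\end{equation}
Next, $\Theta_\ell(v)$ is the number of square roots of $\varpi_v$ in $\cO_F/\ell$. It therefore equals $\alpha_v(\Frob_\ell)$, where $\alpha_v$ is the permutation character of $\Gamma_\bQ$ on the square roots of $\varpi_v$ in $F\otimes\ol\bQ$. This character is unramified outside $\rN v$ and a fixed finite set.

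Now put
\[
g_\fl=f_\fl\,\Theta_\ell,\qquad
\psi_v=\begin{cases}\tr(r_{x_v}\mid\tau)\cdot\alpha_v|_{\Gamma_K}&\text{if }x_v\in U(K),\\0&\text{otherwise.}\end{cases}
\]
We check the hypotheses of Proposition~\ref{prop:artin}. Condition (i) follows from Lemma~\ref{lem:height}, after we make $B_v$ divisible by $\rN v$ and a fixed integer. Condition (ii) holds for every $\fl\in\cL$, because $f_\fl$ factors through the reduction modulo $\ell$ of a Galois-stable $\cO_E\otimes\bZ_\ell$-lattice. Condition (iii) holds by construction; note that if $x_v\notin U(K)$, then its reduction is not in $U$ either.

For (iv), let $\fl,\fl'\in\cL_0$ with $\ell<\ell'$, and put $s_\fl=s'_\fl\epsilon_\fl(\fa)$. The set $\Omega$ and the functions $\Theta_\ell,\Theta_{\ell'}$ are invariant under translation by $\Gamma_{F^{\rm sol}}$. Average over this subgroup first. Lemma~\ref{lem:indep}, Proposition~\ref{prop:avg} and \eqref{eq:recip} give
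\[
\bE(g_\fl)=s_\fl+O(\ell^{-1/2}),\qquad\bE(g_\fl\ol{g_{\fl'}})=s_\fl s_{\fl'}+O(\ell^{-1/2}).
\]
This proves (iv), with $\cL'=\cL_0$.

Let $\psi$ be the resulting Artin character. Both $s_\fl$ and $\psi(\Frob_\fl)$ take finitely many values, so they are equal on a set of density~1. By Chebotarev's theorem, every value of $\psi$ lies in $\{0,\pm1\}$. Also $\psi\ne0$, because $s_\fl\ne0$ on $\cL_1$. Therefore $\psi(1)=1$, and $\psi$ vanishes nowhere. Hence $s_\fl\ne0$ on a set of density~1; that is, $\cL_1$ has density~1.

Fix $\xi$. By Corollary~\ref{cor:orbit}, the tuples $\mathbf t(\fl)$ with $\fl\in\cL_1$ lie in one $\Gamma_K$-orbit. The tuple $\mathbf t(\fl)$ is fixed by $\Frob_\fl$. Indeed, $V_{\Frob_\fl\iota}$ is the Galois conjugate of $V_\iota$, and the traces \eqref{eq:weyl} lie in $K\subset\bQ_\ell$. As $\cL_1$ has density~1, every element of $\Gamma_K$ has a fixed point in the orbit. A transitive action on a finite set with this property is trivial, by Jordan's lemma. So $\mathbf t(\fl)$ is a single $\Gamma_K$-invariant tuple $(t(\xi,\iota))_\iota$.

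This is the assertion of the theorem for the chosen embeddings $j$. Any other embedding inducing $\fl$ is $j\sigma$ with $\sigma\in\Gamma_K$. Using it replaces $V_\iota$ by $V_{\sigma\iota}$, which leaves the tuple unchanged. \qed

\subsection{Proof of the main theorem}

Now let $F'/F$ be arbitrary. For each $c\in\Gal(F'/F)$, restrict the system to the fixed field of $c$. It remains semi-simple and moderate, and $G_\ell^\circ$ is unchanged. Theorem~\ref{thm:coset} gives $m_c$, $\cL_{1,c}$ and $t_c(\xi,\iota)$. Let $N$ be the least common multiple of the $2m_c$. Let $\Pi$ be the set of large primes that do not lie below a degree one prime of $\bQ(\mu_{2m_c})$ outside $\cL_{1,c}$, for any $c$. It has density~1.

Fix $\iota\in J$. Every $\lambda\mid\ell$ is induced by $j\iota$ for some $j$. For $\ell\in\Pi$ we get $\dim\xi^{G_\lambda^\circ}=t_1(\xi,\iota)$, since $m_1=1$. If also $\ell\equiv1\pmod N$, then
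\[
\dim\xi^{G_\lambda}=j\Big(\frac1{[F':F]}\sum_ct_c(\xi,\iota)\Big).
\]
The left side is an integer, so the number in parentheses is that integer. It does not depend on $\lambda$. \qed

\subsection{Further results}

We use \cite[Theorem~1.2]{psw}: for all $\lambda$ above a density~1 set of primes, the distinct absolutely irreducible constituents of $\rho_\lambda$ have irreducible and pairwise non-isomorphic reductions.

\begin{proof}[Proof of Corollary~\ref{cor:irr}]
Let $\xi$ be the conjugation action on $n\times n$ matrices. Then $\rho_\lambda$ is absolutely Lie-irreducible if and only if $\dim\xi^{G_\lambda^\circ}=1$, and absolutely irreducible if and only if $\dim\xi^{G_\lambda}=1$. A set of positive upper density meets $\Pi$. Apply Theorem~\ref{thm:main}, and then the result just quoted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tate}]
The semi-simplifications of the $\rH^{2i}(X_{\ol F},\bQ_\ell(i))$ form a moderate compatible system, by the Weil conjectures and the crystalline comparison theorem. The number $t_\ell$ is the dimension of the $G_\ell^\circ$-invariants, so Theorem~\ref{thm:main}(a) applies. The dimension of the span of the algebraic classes is independent of $\ell$, by comparison with Betti cohomology.
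\end{proof}

The theorem also allows two systems to be compared.

\begin{corollary}
Let $\{\rho_\lambda\}$ and $\{\rho'_\lambda\}$ be moderate compatible systems of representations of $\Gamma_F$ with coefficients in $E$. There are integers $h\ge0$ and $N\ge1$ such that
\[
\dim\Hom_{\Gamma_F}(\rho_\lambda,\rho'_\lambda)=\dim\Hom_{\Gamma_F}(\ol\rho_\lambda,\ol\rho'_\lambda)=h
\]
for all $\ell\equiv1\pmod N$ outside a set of density zero, and all $\lambda\mid\ell$. If the monodromy groups of $\rho_\lambda\oplus\rho'_\lambda$ are connected, one can take $N=1$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main}, applied to $\rho_\lambda^\vee\otimes\rho'_\lambda$, shows that the first dimension is constant. It equals the second by \cite[Theorem~1.2]{psw}, applied to $\rho_\lambda\oplus\rho'_\lambda$.
\end{proof}

\end{document}
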